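# Γ-factors of volume functions and non-simple closed geodesics

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Volume functions: examples
3. Extremal laminations are chains
4. Γ-factors and exponential series
5. Volume functions in fixed genus
6. Volume functions in large genus
7. Appendix: three lemmas

**Abstract.** The *volume function* of a closed geodesic γ is the density of the lengths of geodesics in the mapping class group orbit of γ, integrated over the moduli space. For a simple γ it is a polynomial, by Mirzakhani's theorem. We describe it for non-simple γ.

1. If γ fills a surface with boundary, the Laplace transform of its length over the Teichmüller space is an entire function times a finite product of Γ-functions. The factors are indexed by *simple* curves and arcs.

2. In fixed genus, the volume function is, for large lengths, a polynomial plus a convergent series of decaying exponentials. This series is never zero. This proves a conjecture of Anantharaman and Monk in pointwise form.

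3. The coefficients of the large genus expansion are Friedman–Ramanujan functions in the strong sense. Moreover, their only growing exponentials are $e^{\ell},e^{\ell/2},e^{\ell/3},\dots$. We find the exact order of growth of the leading coefficient.

## 1 Introduction

### 1.1 Laplace transform of volume functions via Γ-functions

#### 1.1.1 Volume functions [AM23], [LeG26]

Let Σ be an oriented surface of genus $g$ with $n$ boundary circles, such that
$$D:=6g-6+2n>0 .$$
Denote by $\mathcal M_{g,n}(L)$ the moduli space of hyperbolic structures on Σ with boundary lengths $L_1,\dots,L_n\ge0$. Length zero means a cusp.

Throughout, γ is an oriented primitive closed geodesic which is not simple. Its *volume function* $V_\gamma$ is defined by the identity, for all test functions $\phi$,
$$\int_{\mathcal M_{g,n}(L)}\ \sum_{\alpha\in{\rm Mod}(\Sigma)\cdot\gamma}\phi(\ell_\alpha)\ d{\rm Vol}_{\rm WP}=\int_0^\infty\phi(\ell)\,V_\gamma(\ell)\,d\ell .\tag{1}$$

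The *surface $S$ filled by* γ is a regular neighbourhood of γ together with the complementary discs. One has $\chi(S)<0$.

By a *curve* in $S$ we mean a simple closed curve, neither contractible nor peripheral. By an *arc* we mean an essential simple arc with ends on $\partial S$. Both are taken up to isotopy. Since γ fills $S$, the geometric intersection number $i(\gamma,c)$ is positive for every curve or arc $c$.

The surface $S$ has boundary unless γ fills a closed surface. In the rest of Section 1.1 we assume $\partial S\neq\emptyset$.

#### 1.1.2 Boundary conditions and chains

Denote by $x_i$ the length of the $i$-th boundary circle of $S$.

**Definition 1.1.** A *boundary condition* $\mathcal B$ divides the boundary circles of $S$ into three kinds:

- *free* circles, whose lengths are arbitrary;
- *glued* circles, which come in pairs $\{i,i'\}$ with $x_i=x_{i'}$;
- *frozen* circles, whose lengths are prescribed.

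Let $\mathcal T_{\mathcal B}$ be the space of marked hyperbolic structures on $S$ satisfying $\mathcal B$. We assume that its dimension $d$ is positive. It carries a measure μ, the product of the Weil–Petersson volume at fixed boundary lengths and the Lebesgue measure in the lengths which vary.

An embedding $S\subset\Sigma$ gives a boundary condition. The circles peripheral in Σ are frozen, two circles bounding an annulus of $\Sigma-S$ are glued, and the others are free.

**Definition 1.2.** Consider a non-empty finite collection $c$ of disjoint curves and arcs, with no ends on frozen circles, and equally many ends on the two circles of each glued pair. It is a *chain* if one can match the ends across each glued pair so that $c$ becomes connected.

So *a chain has either no ends or two ends on the free circles*. If there are no glued circles, a chain is a single curve or a single arc.

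#### 1.1.3 The Laplace transform

Assign a complex variable $t_i$ to each non-frozen circle. For a chain $c$, let $t(c)$ be the sum of the $t_i$ over all ends of its arcs.

**Definition 1.3.** The *Laplace transform of* γ for the boundary condition $\mathcal B$ is
$$Z(s,t):=\int_{\mathcal T_{\mathcal B}}\exp\Bigl(-s\,\ell_\gamma+\sum_i t_ix_i\Bigr)\,d\mu .$$

**Theorem 1.4.** *There is a finite set $\mathcal E$ of chains with the following properties. The integral $Z(s,t)$ converges when ${\rm Re}\,(i(\gamma,c)s-t(c))>0$ for all $c\in\mathcal E$, and*
$$Z(s,t)=\prod_{c\in\mathcal E}\Gamma\bigl(i(\gamma,c)\,s-t(c)\bigr)\cdot(\text{an entire function of }s,t).\tag{2}$$

The set $\mathcal E$ is read off from the Newton polytope of the trace of γ, see Definition 3.3. The simplest case, worked out in Section 2.1, is the following.

**Proposition 1.5.** *Let γ be the figure eight around the circles 1 and 2 of a pair of pants, with all circles free. Then the product in (2) is*
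$$\Gamma(s-t_1-t_3)\,\Gamma(s-t_2-t_3)\,\Gamma(2s-2t_1)\,\Gamma(2s-2t_2)\,\Gamma(2s-2t_3).$$

Nilsson–Passare [NP13] and Berkesch–Forsgård–Passare [BFP14] showed that the Mellin transform of a power of a positive Laurent polynomial has one Γ-factor for each facet of the Newton polytope. The geometric content of Theorem 1.4 is that here each facet is a *connected* object.

The analogous statement for modules over a finite-dimensional algebra, that primitive facet normals are indecomposable, is due to Fei [Fei19, Corollary 4.3]. Integrals over shear coordinates, organised by fans of laminations, appear in [AFSPT23].

### 1.2 Fixed genus: the conjecture of Anantharaman and Monk

For a simple closed geodesic the volume function is a polynomial [Mir07]. For any γ, Mirzakhani [Mir16] proved that
$$\int_0^aV_\gamma(\ell)\,d\ell\sim n_\gamma a^{D},\qquad n_\gamma\in\mathbb Q_{>0}.\tag{3}$$

The pair $\mathbf T=(S,\gamma)$, up to orientation preserving homeomorphism, is the *local type* of γ [AM23]. The function $V_g^{\mathbf T}$ is the sum of the volume functions over the finitely many orbits of local type $\mathbf T$ on the closed surface of genus $g$.

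Anantharaman and Monk conjectured [AM25, §1.1.1] that for a non-simple type, $V_g^{\mathbf T}$ is not a polynomial, but is exponentially close to one as $\ell\to\infty$. The function vanishes for small ℓ, so the first claim has content only for large ℓ. Le Guilloux [LeG26, Theorem 1.1] proved the second claim in an integrated sense.

**Definition 1.6.** An *exponential series* is a function on a half-line $(\ell_0,\infty)$ of the form $\sum_{j=0}^J\ell^jg_j(e^{-\ell/q})$, where $q$ is a positive integer and the $g_j$ are convergent Laurent series with at most a pole at $0$. We write it as
$$\sum_\rho P_\rho(\ell)\,e^{\rho\ell}$$
with polynomials $P_\rho$. The numbers ρ with $P_\rho\ne0$ are its *exponents*.

**Theorem 1.7.** *Let γ be any primitive non-simple closed geodesic on Σ.*

*i) For large ℓ, the function $V_\gamma$ is an exponential series*
$$V_\gamma(\ell)=P_0(\ell)+\sum_{\rho<0}P_\rho(\ell)\,e^{\rho\ell},\qquad\deg P_0=D-1 .$$

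*ii) It is not a polynomial on any half-line $(\ell_0,\infty)$.*

*iii) Suppose that $\partial S\ne\emptyset$. Then each exponent has the form $-j/i(\gamma,c)$, with $c\in\mathcal E$ and $j\in\mathbb Z_{\ge0}$. One has $\deg P_\rho\le D-1$, with equality for infinitely many integers ρ. In particular,*
$$V_\gamma(\ell)=P_0(\ell)+O\bigl(\ell^{D-1}e^{-\ell/M}\bigr),\qquad M:=\max_{c\in\mathcal E}i(\gamma,c).\tag{4}$$

*The same holds for every non-zero $V^{\mathbf T}_g$ of non-simple type, with $\mathcal E$ the union of the sets for its orbits.*

In Section 2.2 we give geodesics on one fixed surface for which (4) is sharp and $M$ is any positive even number. So no rate of decay is uniform in γ. We do not claim that $-1/M$ is an exponent for every γ.

### 1.3 Large genus: the exponents 1, 1/2, 1/3, …

#### 1.3.1 Friedman–Ramanujan functions

Let $V_g$ be the volume of $\mathcal M_g$. By [AM23] there is an asymptotic expansion, valid after integration against a test function,
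$$\frac{V_g^{\mathbf T}(\ell)}{V_g}\sim\sum_{k\ge|\chi(S)|}\frac{f_k^{\mathbf T}(\ell)}{g^k},\qquad g\to\infty .$$
If $S$ is closed, all the coefficients vanish. So we assume $\partial S\neq\emptyset$.

Following Friedman [Fri08], Anantharaman and Monk call $f$ a *Friedman–Ramanujan function* if there are a polynomial $p$ and constants $C,N$ such that
$$|f(\ell)-p(\ell)e^\ell|\le C(1+\ell)^Ne^{\ell/2}\qquad\text{for all }\ell\ge0.\tag{5}$$
The main technical theorem of [AM25] is that $f_k^{\mathbf T}$ satisfies (5) in the *weak sense*, that is, after the left hand side is integrated over $[0,\ell]$. Their proof of the optimal spectral gap rests on it.

**Definition 1.8.** Let $m(\gamma)$ be the minimum of $i(\gamma,c)$ over all arcs $c$ in $S$. An arc attaining it is *minimal*. Let $r(\gamma)$ be the largest number of disjoint, pairwise non-isotopic minimal arcs.

**Theorem 1.9.** *For every non-simple local type $\mathbf T=(S,\gamma)$ and every $k$, the function $f_k^{\mathbf T}$ is locally bounded, and is an exponential series for large ℓ. Each positive exponent equals $1/j$ for an integer $j\ge m(\gamma)$. Thus for some $J$ and $\delta>0$,*
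$$f_k^{\mathbf T}(\ell)=\sum_{j=m(\gamma)}^{J}p_j(\ell)\,e^{\ell/j}+p_0(\ell)+O(e^{-\delta\ell}),\qquad\ell\ge0 .\tag{6}$$
*The degrees of the polynomials $p_j$ are bounded in terms of $S$ and $k$ only.*

**Corollary 1.10.** *The functions $f_k^{\mathbf T}$ satisfy (5) pointwise.*

#### 1.3.2 The exact order of growth

**Theorem 1.11.** *For every non-simple local type there is a constant $C>0$ such that*
$$f^{\mathbf T}_{|\chi(S)|}(\ell)\sim C\,\ell^{\,r(\gamma)-1}\,e^{\ell/m(\gamma)},\qquad\ell\to\infty .$$

Every positive integer occurs as $m(\gamma)$, see Section 2.3. So none of the exponents allowed by Theorem 1.9 can be removed.

**Remark.** Our implied constants depend on γ, while the weak bounds of [AM25] are uniform over all γ filling $S$. So we claim nothing new about the spectral gap. Shearing along arcs, with exponential weights in the boundary lengths, also appears in the recent preprint [R26] on that problem. We use neither its results nor the Friedman–Ramanujan theorem of [AM25].

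*Conclusion.* The Ramanujan exponent $1/2$ is the second term of the sequence $1,\frac12,\frac13,\dots$. Its $j$-th term comes from arcs which cross γ exactly $j$ times.

## 2 Volume functions: examples

In this section $S$ is a pair of pants. Let $a,b$ be loops around the circles 1 and 2, such that $ab$ goes around the circle 3. There are exactly six arcs $c_{ij}$, $1\le i\le j\le3$, where $c_{ij}$ joins the circles $i$ and $j$.

### 2.1 Figure eight

Let $\gamma=ab^{-1}$ and $X_i=2\cosh(x_i/2)$. Then
$$2\cosh(\ell_\gamma/2)=X_1X_2+X_3 .\tag{7}$$

*Proof of Proposition 1.5.* We apply Definition 3.3. By (7), $\ell_\gamma=\max(x_1+x_2,x_3)+O(1)$. Integral shear vectors correspond to integral $x$ with even sum. The primitive vectors on the edges of the two domains of linearity in the octant are
$$(1,0,1),\quad(0,1,1),\quad(2,0,0),\quad(0,2,0),\quad(0,0,2).$$
They are the arcs $c_{13},c_{23},c_{11},c_{22},c_{33}$, which cross γ respectively $1,1,2,2,2$ times. ∎

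One of the terms of $f_1^{\mathbf T}$ is, up to a constant, the push-forward of $\prod\sinh(x_i/2)\,dx_i=dX_1dX_2dX_3$ by $\ell_\gamma$. Put $U=2\cosh(\ell/2)-2$. By (7) its density, for $U\ge4$, is
$$\sinh(\ell/2)\,\bigl(U\log(U/4)-U+4\bigr).$$
It contains both $\ell e^\ell$ and $\ell e^{\ell/2}$. Here $m(\gamma)=1$ and $r(\gamma)=2$.

### 2.2 Sphere with four cusps

Embed $S$ in a sphere with four cusps so that the circles 2 and 3 become cusps. Put $x=x_1$ and $\gamma_k=a^kb^{-1}$, $k\ge1$. Formula (7) and the Cayley–Hamilton identity give
$$2\cosh(\ell_{\gamma_k}/2)=2\sum_{j=-k}^ke^{jx/2}.$$
So $\ell=kx+2\log2+2e^{-x/2}+O(e^{-x})$. Up to a constant factor, $V_{\gamma_k}=x\,dx/d\ell$. Setting $\xi=(\ell-2\log2)/k$, we get
$$x\,\frac{dx}{d\ell}=\frac{\xi}{k}+\frac{\xi\,e^{-\xi/2}}{k^2}\,(1+o(1)).$$
The only chain is $c_{11}$, and $i(\gamma_k,c_{11})=2k$. Since $D=2$, the error term in (4) is attained.

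### 2.3 A geodesic with growth $e^{\ell/m}$

Take a cyclic word with $p\ge1$ letters $a$, $q\ge1$ letters $b^{-1}$, and $2h$ changes of letter. It crosses $c_{13},c_{23},c_{12},c_{11},c_{22},c_{33}$ respectively
$$p,\quad q,\quad p+q,\quad2p,\quad2q,\quad2h$$
times. For the primitive word $\gamma=a(ab^{-1})^m$ we have $p=m+1$ and $q=h=m$. So $m(\gamma)=m$ and $r(\gamma)=1$. Theorem 1.11 gives $f_1^{\mathbf T}(\ell)\sim Ce^{\ell/m}$.

## 3 Extremal laminations are chains

In Sections 3 and 4 we assume $\partial S\ne\emptyset$ and fix a boundary condition $\mathcal B$.

### 3.1 Shear coordinates

Choose an ideal triangulation of the interior of $S$, with the set of edges $E$. We recall three standard facts, see [FG06], [FG07].

1. Gluing ideal triangles with shears $y\in\mathbb R^E$ gives a hyperbolic structure on $S$. Its $i$-th boundary length is $|x_i(y)|$, where $x_i(y)$ is the sum of the $y_e$ over the ends of edges at the $i$-th circle. The forms $x_i$ are linearly independent. The cone $\{x_i\ge0\ \forall i\}$ is the space of all marked hyperbolic structures on $S$ with geodesic boundary or cusps.

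2. The Weil–Petersson Poisson structure has constant coefficients in these coordinates. Its symplectic leaves are the fibres of the map $(x_i)$.

3. The holonomy of γ is a product of the matrices ${\rm diag}(e^{y_e/2},e^{-y_e/2})$, one for each edge crossed, and of the matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, one for each triangle crossed.

By the third fact, there is a finite set $A\subset\frac12\mathbb Z^E$ such that
$$F(y):=2\cosh\frac{\ell_\gamma(y)}2=\sum_{a\in A}n_a\,e^{\langle a,y\rangle},\qquad n_a\in\mathbb Z_{>0},\qquad A-A\subset\mathbb Z^E.\tag{8}$$
Since γ is not peripheral, $F>2$ on $\mathbb R^E$. Set
$$I(y):=2\max_{a\in A}\langle a,y\rangle .$$
By (8), uniformly on $\mathbb R^E$,
$$\ell_\gamma(y)=I(y)+O(1).\tag{9}$$

Let $H\subset\mathbb R^E$ be the subspace where $x_i=0$ for frozen $i$, and $x_i=x_{i'}$ for glued pairs. Let $C:=H\cap\{x_i\ge0\ \forall i\}$. Choose $y_0$ such that $x_i(y_0)$ is the prescribed length for frozen $i$, and is zero for the other $i$. By the first two facts,
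$$\mathcal T_{\mathcal B}=y_0+C,\qquad\dim H=\dim C=d,$$
and μ is a Lebesgue measure. We denote it, and the corresponding measure on $H$, by $dy$.

### 3.2 Laminations and the function $I$

A *lamination* is a finite collection of disjoint curves and arcs, up to isotopy, with a sign at each boundary circle met by an arc. Parallel components are allowed.

We recall how $y\in\mathbb Z^E$ defines a lamination. An ideal triangle contains three pairwise tangent horocyclic segments of length 1. They cut it into a central region and three spikes. Collapse the central region, and each horocyclic segment in the spikes, to a point. This is a 1-Lipschitz map onto an infinite tripod, isometric on each side of the triangle.

On the universal cover of the surface with shears $y$, these maps glue to an equivariant 1-Lipschitz map π onto a tree $\mathbb T$. Its fibres are connected. Since $y$ is integral, $\mathbb T$ is simplicial with edges of length 1. The preimages of the midpoints of the edges project to disjoint simple loops and lines in $S$. Deleting the peripheral loops, and taking the signs of the $x_i(y)$, we get a lamination $\lambda(y)$.

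**Theorem 3.1** (Thurston, Fock–Goncharov; see [FG07], [FG06, §12]). *The map $y\mapsto\lambda(y)$ is a bijection from $\mathbb Z^E$ to the set of laminations. The lamination $\lambda(y)$ has $|x_i(y)|$ ends on the $i$-th circle. The inverse map $\lambda\mapsto y(\lambda)$ is a sum over the components of λ.*

The next lemma is also known. We include a proof, since it is usually stated for simple γ.

**Lemma 3.2.** *For $y\in\mathbb Z^E$ one has $I(y)=i(\gamma,\lambda(y))$. Moreover $I>0$ on $\mathbb R^E-\{0\}$.*

*Proof.* The tree $\mathbb T$ is dual to the lifted family of loops and lines, and γ can be pushed off the peripheral loops. So the translation length τ of γ on $\mathbb T$ equals $i(\gamma,\lambda(y))$.

Replacing $y$ by $Ry$, $R>0$, multiplies the metric of $\mathbb T$ by $R$. Since π is 1-Lipschitz, $\ell_\gamma(Ry)\ge R\tau$.

Conversely, take a vertex $o$ of $\mathbb T$ moved by γ a distance τ. The fibres of π are connected. So the segment $[o,\gamma o]$ lifts to a path representing γ, made of τ segments of length $R$ on edges of the triangulation and finitely many horocyclic segments. The latter have length at most 1, and their number does not depend on $R$. Hence $\ell_\gamma(Ry)=R\tau+O(1)$, and (9) gives $I(y)=\tau$.

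The set $\{I\le0\}$ is a rational polyhedral cone. Since γ fills $S$, it contains no non-zero integral point. So it is $\{0\}$. ∎

### 3.3 Extremal laminations

For $a\in A$ put
$$C_a:=\{y\in C\mid I(y)=2\langle a,y\rangle\}.$$
These are rational polyhedral cones covering $C$. By Lemma 3.2 they contain no lines.

**Definition 3.3.** A primitive vector $v\in\mathbb Z^E$ is *extremal* if it spans an extreme ray of some $C_a$. We let $\mathcal E$ be the finite set of the laminations $\lambda(v)$ with $v$ extremal.

**Proposition 3.4.** *Each element of $\mathcal E$ is a chain.*

*Proof.* Let $v$ span an extreme ray of $C_a$. Since $v\in C$, the lamination $\lambda(v)$ has positive signs, no ends on frozen circles, and equally many ends on the two circles of each glued pair. Match these ends in any way. This divides $\lambda(v)$ into chains. Let $\lambda'$ be one of them, and $\lambda''$ the union of the others.

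Put $v'=y(\lambda')$ and $v''=y(\lambda'')$. By Theorem 3.1 both vectors lie in $C$, and $v=v'+v''$. Intersection numbers add over disjoint components. So by Lemma 3.2,
$$I(v')+I(v'')=I(v)=2\langle a,v'\rangle+2\langle a,v''\rangle .$$
Since $I\ge2\langle a,\cdot\rangle$ everywhere, both $v'$ and $v''$ lie in $C_a$.

The ray of $v$ is extreme, so they are non-negative multiples of $v$. The multiples are integers, since $v$ is primitive. As $v'\ne0$, we get $v''=0$. So $\lambda''$ is empty. ∎

For an extremal $v$ with $c=\lambda(v)$ we write
$$m_v:=I(v)=i(\gamma,c)\in\mathbb Z_{>0},\qquad t(v):=\sum_it_i\,x_i(v)=t(c).$$

## 4 Γ-factors and exponential series

### 4.1 Decomposition into sectors

The $d$-dimensional cones $C_a$ cover $C$, and two of them either coincide or have disjoint interiors. Triangulate each of them without adding new rays. We call the resulting simplicial cones *sectors*.

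Let σ be a sector, spanned by extremal vectors $v_1,\dots,v_d$, and put $m_j:=m_{v_j}$. We use the coordinates
$$y=y_0+\sum_j\xi_jv_j,\qquad u_j=e^{-\xi_j}\in(0,1].$$
Then $dy=J_\sigma\,du/u$, where $J_\sigma>0$ is a constant and $du/u:=\prod du_j/u_j$. We write $u^z:=\prod u_j^{z_j}$ and $\mathbf m=(m_1,\dots,m_d)$.

**Lemma 4.1.** *On $y_0+\sigma$ one has*
$$F^2=u^{-\mathbf m}\,U_\sigma(u)^2,\qquad e^{\ell_\gamma}=u^{-\mathbf m}\,G_\sigma(u),$$
*where $U_\sigma$ is a polynomial, and $G_\sigma$ is positive and real analytic near the closed cube $[0,1]^d$.*

*Proof.* Let $\sigma\subset C_a$. By (8), $F=u^{-\mathbf m/2}U_\sigma$, where
$$U_\sigma(u)=\sum_{a'\in A}n_{a'}\,e^{\langle a',y_0\rangle}\prod_ju_j^{\langle a-a',v_j\rangle}.$$
The powers are non-negative integers. So $U_\sigma$ is a polynomial with positive coefficients, and the term $a'=a$ shows that $U_\sigma(0)>0$. Solving $F=2\cosh(\ell_\gamma/2)$, we get
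$$G_\sigma=\tfrac14\Bigl(U_\sigma+\sqrt{U_\sigma^2-4u^{\mathbf m}}\Bigr)^2 .$$
The expression under the root is positive on the closed cube. If all $u_j>0$, this is the inequality $F>2$. Otherwise $u^{\mathbf m}=0$, since all $m_j\ge1$. ∎

*Proof of Theorem 1.4.* By Lemma 4.1,
$$Z(s,t)=\sum_\sigma J_\sigma\int_{[0,1]^d}u^z\,G_\sigma(u)^{-s}\,\frac{du}u,\qquad z_j=m_js-t(v_j).\tag{10}$$
Each integral converges when all ${\rm Re}\,z_j>0$. By Lemma 7.1 with $\alpha=0$, it becomes entire after division by $\prod_j\Gamma(z_j)$.

The vectors $v_1,\dots,v_d$ give distinct elements of $\mathcal E$, and $1/\Gamma$ is entire. So each term of (10), divided by the product in (2), is entire. The elements of $\mathcal E$ are chains by Proposition 3.4. ∎

### 4.2 From the poles to pointwise expansions

Consider a weight
$$w=Q(x)\exp\Bigl(\sum_i t_ix_i\Bigr),\qquad t_i\in\mathbb Q,$$
where $Q$ is a polynomial of degree $e$ in the lengths of the non-frozen circles.

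**Proposition 4.2.** *The push-forward of $w\,d\mu$ by $\ell_\gamma$ has a density $W$, which is locally bounded if $d\ge2$. For large ℓ it is an exponential series with $\deg P_\rho\le d+e-1$. Each exponent has the form*
$$\rho=\frac{t(c)-j}{i(\gamma,c)},\qquad c\in\mathcal E,\quad j\in\mathbb Z_{\ge0}.\tag{11}$$

*Proof.* 1. By (8) and Lemma 3.2, the restriction of $F$ to $y_0+H$ is proper and has a positive definite Hessian. Let $y_*$ be its minimum point, and use polar coordinates $y_*+R\theta$. The function $\ell_\gamma$ increases along each ray, and on any compact set $\partial_R\ell_\gamma\ge c_0R$ with $c_0>0$. The density vanishes for $\ell<\ell_\gamma(y_*)$. For larger ℓ it is
$$W(\ell)=\int_{S^{d-1}}(w\cdot\mathbf 1_{y_0+C})(y_*+R\theta)\,\frac{R^{d-1}}{\partial_R\ell_\gamma}\,d\theta ,$$
where $R=R(\ell,\theta)$ solves $\ell_\gamma=\ell$. This is locally bounded if $d\ge2$.

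2. In the coordinates $u$ on a sector, $F$ is semialgebraic. The density of $w\,d\mu$ is a monomial with rational powers times a polynomial in the $\log u_j$. The sublevel sets of $F$ are compact in $(0,1]^d$. By Lemma 7.2, $\int_0^\ell W$ is an exponential series for large ℓ. Hence so is its derivative $W=\sum P_\rho e^{\rho\ell}$.

3. For any $B>0$, the difference $W-\sum_{\rho\ge-B}P_\rho e^{\rho\ell}$ is $O(e^{-B\ell})$ at infinity. So the Laplace transform $\widehat W(s)=\int_0^\infty e^{-s\ell}W(\ell)\,d\ell$ is meromorphic on $\mathbb C$. Its principal part at ρ is obtained from $P_\rho$ by the rule
$$\ell^j\longmapsto j!\,(s-\rho)^{-j-1}.\tag{12}$$
So the exponents of $W$ are the poles of $\widehat W$, and $\deg P_\rho+1$ is the order of the pole.

4. On a sector write $Q=\sum_{|\alpha|\le e}q_{\sigma,\alpha}\,\xi^\alpha$. With $z_j$ as in (10),
$$\widehat W(s)=\sum_{\sigma,\alpha}J_\sigma\,q_{\sigma,\alpha}\int_{[0,1]^d}u^z\,(-\log u)^\alpha\,G_\sigma(u)^{-s}\,\frac{du}u .\tag{13}$$
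By Lemma 7.1 its poles have order at most $d+e$, and lie where some $z_j$ is a non-positive integer. This gives (11). ∎

## 5 Volume functions in fixed genus

### 5.1 The coefficients of the top power of ℓ

Let $f$ be a finite linear combination of exponentials of linear forms on $\mathbb R^E$. Denote by ${\rm CT}(f)$ the sum of those of its terms which are constant on $y_0+H$. For an integer $N\ge1$, the function $2\cosh(N\ell_\gamma)$ is a polynomial in $F^2$, so its constant term is defined.

**Proposition 5.1.** *In Proposition 4.2 let $t=0$. Let $Q_e$ be the homogeneous part of $Q$ of degree $e$, and put*
$$\kappa:=\frac1{(d+e-1)!}\int_CQ_e\,\exp(-I)\,dy .$$
*Then the coefficient of $\ell^{d+e-1}$ in $P_0$ is κ. For each integer $N\ge1$, its coefficient in $P_{-N}$ is*
$$\kappa\cdot{\rm CT}\bigl(2\cosh(N\ell_\gamma)\bigr).$$

*Proof.* Let $N\ge0$. By (12) we need the coefficient of $(s+N)^{-d-e}$ in (13). Here $z_j+Nm_j=m_j(s+N)$.

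A term in Lemma 7.1 can have a pole of order $d+e$ only if $|\alpha|=e$, $K=\{1,\dots,d\}$, and $n_j=Nm_j$ for all $j$. So the sector σ contributes
$$J_\sigma\sum_{|\alpha|=e}q_{\sigma,\alpha}\prod_j\frac{\alpha_j!}{m_j^{\alpha_j+1}}\cdot[u^{N\mathbf m}]\,G_\sigma^N\ =\ \int_\sigma Q_e\,\exp(-I)\,dy\cdot[u^{N\mathbf m}]\,G_\sigma^N .$$
The brackets denote the Taylor coefficient at $u=0$. For $N=0$ it equals 1.

For $N\ge1$, Lemma 4.1 gives
$$u^{N\mathbf m}\cdot2\cosh(N\ell_\gamma)=G_\sigma^N+u^{2N\mathbf m}G_\sigma^{-N}.$$
The last summand does not contribute to the coefficient of $u^{N\mathbf m}$. So $[u^{N\mathbf m}]G_\sigma^N$ is the constant term of the Laurent polynomial $2\cosh(N\ell_\gamma)$ in $u$. This is ${\rm CT}(2\cosh(N\ell_\gamma))$, which does not depend on σ. It remains to sum over the sectors. ∎

### 5.2 Proof of Theorem 1.7 when $S$ has boundary

Let $\mathcal B$ be the boundary condition given by $S\subset\Sigma$. Since $D>0$, we have $d\ge1$.

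We use the integration formula of [AM23, §5] and [LeG26, §2.4]. It says that $V_\gamma$ is the density of the push-forward of $Q\,d\mu$ by $\ell_\gamma$, where $Q$ is a positive constant times the product of the following factors:

- one factor $x_i$ for each free circle and for each glued pair;
- the volume polynomial of each component of $\Sigma-S$ which is not an annulus.

The degree of a volume polynomial is the dimension of its moduli space, and all its even monomials up to this degree have positive coefficients [Mir07]. Each such component is adjacent to a free circle. Hence $d+e=D$, and $Q_e$ is non-zero with non-negative coefficients. So $\kappa>0$.

Propositions 4.2 and 5.1 now give i), the form of the exponents, the bound $\deg P_\rho\le D-1$, and (4). These statements pass to the finite sum $V_g^{\mathbf T}$.

We treat the remaining claims for a finite sum $\sum_\gamma V_\gamma$, which covers both $V_\gamma$ and $V_g^{\mathbf T}$. By Proposition 5.1, the coefficient of $\ell^{D-1}$ in $P_{-N}$ is
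$$b_N=\sum_\gamma\kappa_\gamma\,{\rm CT}_\gamma\bigl(2\cosh(N\ell_\gamma)\bigr),\qquad\kappa_\gamma>0 .$$
Suppose that only finitely many $b_N$ are non-zero. The identity
$$F^{2j}=\binom{2j}j+\sum_{N=1}^j\binom{2j}{j-N}\,2\cosh(N\ell_\gamma)$$
then gives $\sum_\gamma\kappa_\gamma\,{\rm CT}_\gamma(F^{2j})=O(4^j)$.

All these constant terms are non-negative by (8). For each γ, Lemma 7.3 gives
$$\limsup_{j\to\infty}{\rm CT}_\gamma(F^{2j})^{1/2j}\ge F(y_*)>2 .$$
This is a contradiction. So infinitely many $b_N$ are non-zero, which proves iii) and ii). ∎

### 5.3 Proof of Theorem 1.7 when γ fills a closed surface

Here the local type consists of a single orbit, and only i) and ii) are claimed. Up to a positive rational factor, $V_\gamma$ is the push-forward by $\ell_\gamma$ of the measure $\prod dl_j\,d\tau_j$ on the Teichmüller space. Here $l_j,\tau_j$ are Fenchel–Nielsen coordinates. We use two classical facts.

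1. The function $\ell_\gamma$ is real analytic and proper. Its only critical point is a non-degenerate minimum [Ker83], [Wol87]. Let $\ell_*>0$ be the minimal value.

2. The holonomy matrices are obtained from the variables $e^{l_j},e^{\tau_j}$ by arithmetic operations and square roots [Mas01]. So in these variables $F=2\cosh(\ell_\gamma/2)$ is a semialgebraic function defined over $\mathbb Q$.

i) By Lemma 7.2, $\int_0^\ell V_\gamma$ is an exponential series for large ℓ. By [LeG26, Corollary 1.2] it is a polynomial of degree $D$ up to an exponentially small error. So the series has no positive exponents, and its term with exponent zero is this polynomial. Differentiating, we get i).

ii) Since $\ell_\gamma$ is a proper analytic submersion over $(\ell_*,\infty)$, the function $V_\gamma$ is analytic there. Suppose that it is a polynomial on some half-line. Then $V_\gamma=P_0$ on $(\ell_*,\infty)$, and
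$$e^{s\ell_*}\int_0^\infty e^{-s\ell}V_\gamma(\ell)\,d\ell=\sum_{j=0}^{D-1}P_0^{(j)}(\ell_*)\,s^{-j-1}.\tag{14}$$
By (3), the coefficient of $s^{-D}$ is the non-zero rational number $D!\,n_\gamma$.

On the other hand, the minimum point of $F$ is unique, so it is definable over $\mathbb Q$. Hence its coordinates $e^{l_j},e^{\tau_j}$ are algebraic numbers. So are the Taylor coefficients at this point of $F$ and of the density of the measure. Since $d\ell/dF=2(F^2-4)^{-1/2}$, the same holds for $\ell_\gamma-\ell_*$.

By Laplace's method, as $s\to+\infty$ the left hand side of (14) has an asymptotic expansion
$$\pi^{D/2}\sum_{j\ge0}a_j\,s^{-D/2-j}.$$
The $a_j$ are rational expressions in these Taylor coefficients and the square root of the Hessian determinant, so they are algebraic. Comparing the coefficients of $s^{-D}$ gives $D!\,n_\gamma=\pi^{D/2}a_{D/2}$. This contradicts the transcendence of π. ∎

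## 6 Volume functions in large genus

In this section there are no frozen circles, so we take $y_0=0$.

### 6.1 Proof of Theorem 1.9

We use the description of the coefficients from [AM23, §5], recalled in [AM25, §1.3.3]. The function $f_k^{\mathbf T}$ is a finite linear combination of the densities of push-forwards by $\ell_\gamma$ of measures
$$\prod_{i\ {\rm free}}x_i^{k_i}\,h_i(x_i/2)\prod_{\{i,i'\}\ {\rm glued}}x_i\ \ d\mu,\qquad h_i\in\{1,\cosh,\sinh\},$$
for various boundary conditions. The integers $k_i\ge0$ are bounded in terms of $S$ and $k$.

So $f_k^{\mathbf T}$ is a linear combination of densities $W$ from Proposition 4.2, with $t_i\in\{0,\pm\frac12\}$ on the free circles and $t_i=0$ on the glued ones.

The dimension $d$ is $3|\chi(S)|$ minus the number of glued pairs. As $S$ has at most $|\chi(S)|+2$ boundary circles, $d\ge2$. Hence $f_k^{\mathbf T}$ is locally bounded. It is an exponential series for large ℓ, with degrees bounded in terms of $S$ and $k$.

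A chain has no ends or two ends on the free circles. So for $c\in\mathcal E$,
$$t(c)\in\{0,\pm\tfrac12,\pm1\}.$$
The number (11) is positive only if $j=0$ and $t(c)$ is $1$ or $\frac12$. It then equals $1/i(\gamma,c)$ or $1/(2i(\gamma,c))$. In both cases $c$ contains an arc, so $i(\gamma,c)\ge m(\gamma)$. This gives (6). ∎

Corollary 1.10 follows, since (6) has no exponent strictly between $\frac12$ and $1$.

### 6.2 Proof of Theorem 1.11

**1. The leading coefficient.** We recall how it arises from the integration formula, see [AM23, §5]. Consider the embeddings of $S$ whose complement has exactly one component which is not an annulus, say of signature $(g',n')$. As $g\to\infty$, by [MZ15] and [MP19],
$$\frac{V_{g',n'}(0)}{V_g}\sim(8\pi^2g)^{-|\chi(S)|},\qquad\frac{V_{g',n'}(x)}{V_{g',n'}(0)}\to\prod_i\frac{\sinh(x_i/2)}{x_i/2}.$$
The other embeddings contribute only to higher orders in $1/g$.

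So the Laplace transform of $f^{\mathbf T}_{|\chi(S)|}$ is a linear combination, with positive coefficients, of the integrals
$$Z_{\mathcal B}(s)=\int_Ce^{-s\ell_\gamma}\prod_{i\ {\rm free}}2\sinh(x_i/2)\prod_{\{i,i'\}\ {\rm glued}}x_i\ \ dy .$$
Here $\mathcal B$ runs over the boundary conditions with at least one free circle.

Write $m=m(\gamma)$ and $r=r(\gamma)$. We claim that these integrals converge for real $s>1/m$, and that their sum is comparable to $(s-1/m)^{-r}$ as $s\downarrow1/m$. Then the pole at $1/m$ has order exactly $r$, with a positive leading coefficient. So the theorem follows from (12) and Theorem 1.9.

**2. Tight vectors.** Put $\nu(y):=\frac12\sum_{i\ {\rm free}}x_i(y)$. For integral $y\in C$, the lamination $\lambda(y)$ has at least $\nu(y)$ arcs. So by Lemma 3.2,
$$I(y)\ge m\,\nu(y).$$
Equality holds exactly when every component of $\lambda(y)$ is a minimal arc with both ends on free circles.

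Call an extremal vector *tight* if equality holds for it. A tight vector has $x_i=0$ for all glued $i$. Let $p(\sigma)$ be the number of tight generators of a sector σ. The function $I-m\nu$ is linear and non-negative on σ. Its zero set in σ is the face spanned by the tight generators, of dimension $p(\sigma)$.

We have $p(\sigma)\le r$. Indeed, each integral point of this face is a combination of the vectors $y(c)$ of at most $r$ minimal arcs $c$. There are finitely many minimal arcs, since $\{I\le m\}$ is compact. So the face lies in a finite union of subspaces of dimension at most $r$.

**3. The upper bound.** By (9) and the inequality $2\sinh(x/2)\le e^{x/2}$, for $1/m<s\le2$ the integral over σ is at most a constant times
$$\int_{\mathbb R_{\ge0}^d}\exp\Bigl(-\sum_j\bigl(m_js-\nu(v_j)\bigr)\xi_j\Bigr)\prod_{\{i,i'\}\ {\rm glued}}x_i\ \ d\xi .$$
For a tight $v_j$ the coefficient of $\xi_j$ is $ms-1$, and the polynomial factor does not depend on $\xi_j$. For the other $v_j$ the coefficient is bounded below by a positive constant. So the integral is $O((s-1/m)^{-p(\sigma)})$, and $p(\sigma)\le r$.

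**4. The lower bound.** Take all circles free. Let $c_1,\dots,c_r$ be disjoint, pairwise non-isotopic minimal arcs, with positive signs. The vectors $y(c_j)$ are linearly independent: an integral relation between them would give two different laminations with the same vector, contrary to Theorem 3.1.

On the $r$-dimensional cone which they span, $I=m\nu$. So this cone is covered by the faces from step 2, and some sector σ has $p(\sigma)=r$.

For each $i$, the numbers $x_i(v_j)$ are non-negative integers, not all zero. So on the part of σ where all $\xi_j\ge1$ we have $x_i\ge1$, and $2\sinh(x_i/2)\ge(1-e^{-1})e^{x_i/2}$. By (9), the integral over this part is at least a positive constant times $(s-1/m)^{-r}$. ∎

## 7 Appendix: three lemmas

**Lemma 7.1.** *Let $\varphi(u,s)$ be smooth on $[0,1]^d\times\mathbb C$ and holomorphic in $s$. Let $\alpha\in\mathbb Z_{\ge0}^d$, and let $B$ be a positive integer. Then for ${\rm Re}\,z_j>0$,*
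$$\int_{[0,1]^d}u^z(-\log u)^\alpha\,\varphi(u,s)\,\frac{du}u=\sum_{K\subset\{1,\dots,d\}}\ \sum_{n\in\{0,\dots,B-1\}^K}H_{K,n}(z,s)\prod_{j\in K}\frac{\alpha_j!}{(z_j+n_j)^{\alpha_j+1}} .$$
*The functions $H_{K,n}$ are holomorphic for $s\in\mathbb C$ and ${\rm Re}\,z_j>-B$. For $K=\{1,\dots,d\}$, the function $H_{K,n}$ is the Taylor coefficient $[u^n]\varphi(u,s)$.*

*Proof.* In one variable, write $\varphi=\sum_{n<B}\varphi_nu^n+u^B\widetilde\varphi$, with $\widetilde\varphi$ smooth. One has
$$\int_0^1u^{z+n}(-\log u)^\alpha\,\frac{du}u=\frac{\alpha!}{(z+n)^{\alpha+1}},$$
and the integral of the remainder is holomorphic for ${\rm Re}\,z>-B$. Apply this in each variable in turn. The set $K$ records the variables in which a Taylor term is taken. ∎

A function is *constructible* if it is a finite sum of finite products of globally subanalytic functions and logarithms of positive globally subanalytic functions. Semialgebraic functions are globally subanalytic.

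**Lemma 7.2.** *Let Φ be a semialgebraic function and ψ a constructible function on a semialgebraic set $X\subset\mathbb R^d$. Suppose that ψ is integrable on each sublevel set of Φ. Then*
$$\Psi(\ell)=\int_{\{\Phi\le2\cosh(\ell/2)\}}\psi(u)\,du$$
*is an exponential series for large ℓ.*

*Proof.* Put $T=e^{\ell/2}$. The integrand $\psi\cdot\mathbf 1_{\Phi\le T+1/T}$, extended by zero, is a constructible function of $(T,u)$, integrable in $u$ for each $T>0$. By the theorem of Cluckers and Miller [CM11, Theorem 1.3], the integral of such a function is a constructible function of $T$.

For large $T$, a globally subanalytic function of $T$ is a convergent Laurent series in $T^{-1/q}$ for some $q$, with at most a pole [vdD86]. The logarithm of a positive one is a multiple of $\log T$ plus a series of the same kind. So Ψ is a polynomial in $\log T$ with such series as coefficients. ∎

**Lemma 7.3.** *Let $f(y)=\sum_{a\in A}c_a\,e^{\langle a,y\rangle}$ be a function on a rational subspace $H\subset\mathbb R^E$, where $A\subset\mathbb Q^E$ is finite and all $c_a>0$. Suppose that $f$ attains its minimum. Then*
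$$\limsup_{j\to\infty}{\rm CT}(f^{2j})^{1/2j}\ge\min f .$$

*Proof.* Translations do not change constant terms, so we may assume that the minimum is at $0$. Then $p_a:=c_a/f(0)$ is a probability vector with $\sum p_a\,a|_H=0$. Such vectors form a rational polytope, so there are rational ones $q$ arbitrarily close to $p$.

If $N$ is even and all $Nq_a$ are integers, then
$${\rm CT}(f^N)\ge\frac{N!}{\prod_a(Nq_a)!}\prod_ac_a^{Nq_a}.$$
By Stirling's formula, the $N$-th root of the right hand side tends to $\prod_a(c_a/q_a)^{q_a}$. This tends to $f(0)$ as $q\to p$. ∎
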